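\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DO}{\mathcal{D}_0}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}

\title[Nonpositively Curved Geometries on the Manifold of Metrics]{Nonpositively Curved Geometries on the Manifold of Riemannian Metrics over a Closed Manifold}
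\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the identity component of the diffeomorphism group of a closed manifold of dimension at least two has a fixed point whenever it acts isometrically on a complete CAT(0) space. The action need not be continuous. As a consequence, every diffeomorphism-invariant CAT(0) geometry on the manifold of Riemannian metrics is incomplete, and the orbits of the identity component are bounded in it. In addition, we show that this incompleteness can be reduced to a single point. We construct an invariant Riemannian metric whose completion is a CAT(0) space consisting of the Sobolev metrics and one further point. Unlike the $L^2$ metric, it induces a metric space structure on the moduli space.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is nonpositive curvature on the manifold $\M$ of smooth Riemannian metrics on a closed, connected manifold $M$ of dimension $n\ge2$. We write $\D$ for the group of $C^\infty$ diffeomorphisms of $M$ and $\DO$ for its identity component. A \emph{Hadamard space} is a nonempty complete CAT(0) space. Our main result is a fixed point theorem.

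\begin{thmA}
Every isometric action of $\DO$ on a Hadamard space has a global fixed point. In particular, if a $\DO$-invariant distance on $\M$ has a CAT(0) completion, then it is incomplete and all $\DO$-orbits are bounded.
\end{thmA}

We assume nothing about the dimension, local compactness or separability of the space, and $\DO$ is regarded as an abstract group. The theorem does not follow from any boundedness of $\DO$ itself, which has unbounded orbits in $\M$ for the invariant uniform distance. It is false for the circle, and it is false for the volume-preserving subgroup of $\DO$ (Remark \ref{rmk:sharp}). The property it asserts is also much stronger than the fixed point property on Hilbert spaces. For instance, $\mathrm{SL}_3(\R)$ has the latter property, yet it acts properly on its symmetric space.

By Theorem A, a nonpositively curved completion of $\M$ always contains a point that is not a Riemannian metric of any regularity. Our second result says that one such point is enough. Let $\M^s$ be the manifold of metrics of Sobolev class $H^s$.

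\begin{thmB}
For every integer $s\ge n+4$ there is a smooth $\D$-invariant Riemannian metric on $\M$ whose completion is a Hadamard space of the form $\M^s\cup\{0\}$. Its distance function induces a metric space structure on $\M/\D$.
\end{thmB}

The model for both theorems is the $L^2$ metric used by Ebin \cite{Eb}. Its curvature was computed by Freed and Groisser \cite{FG} and by Gil-Medrano and Michor \cite{GM}, and is nonpositive. Clarke proved that it makes $\M$ a metric space \cite{C1}, described the completion \cite{C2}, and showed that the completion is CAT(0) \cite{C3}. This geometry has two drawbacks. Its completion contains a great many degenerate tensors, and, as Mio \cite{Mio} recently proved in answer to a question of Clarke, the induced distance on $\M/\D$ sees only the total volume. Stronger invariant metrics are available \cite{Eb,BHM}, so it is natural to ask whether the drawbacks can be removed without giving up nonpositive curvature. Theorems A and B answer this question: the second can be removed entirely, and the first up to exactly one point.

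There is also a motivation from group theory. The metrics with a fixed volume form complete to a Hadamard space on which the volume-preserving diffeomorphisms act with unbounded orbits. This action was applied to rigidity by Fisher and Silberman \cite{FS}, and to the Novikov conjecture by Gong, Wu and Yu \cite{GWY}. To treat diffeomorphisms that do not preserve a volume, Gong, Wu, Xie and Yu \cite{GWXY} passed to continuous fields of such spaces. Theorem A shows that no single Hadamard space can play the same role for all of $\DO$.

The closest earlier fixed point results we know of concern groups with bounded orbits in \emph{every} metric space. These include homeomorphism groups of spheres (Calegari, Freedman and Cornulier \cite{CF}) and diffeomorphism groups of $\R^n$ with no support condition (Le Roux and Mann \cite{LM}). For the higher Brin--Thompson groups, which are combinatorial relatives of $\DO$, Sauer and Schesler \cite{SS} have proved the fixed point property on Hilbert spaces when the dimension parameter is large.

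We proceed as follows.

Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:actions} contains two general arguments. One produces almost fixed points by the circumcenter method of Breuillard and Fujiwara \cite{BF}, and the other reduces Theorem A to a statement in a coordinate chart. In Section \ref{sec:main} we prove Theorem A. The key step is to find a set of diffeomorphisms with $N$ commuting conjugates, all of whose products have word length $O(\log N)$, and to play this against the $\sqrt N$ growth that nonpositive curvature requires. This strategy was suggested by the metric cotype inequality of Eskenazis, Mendel and Naor \cite{EMN}, although we do not use that inequality. Section \ref{sec:cone} proves Theorem B.

\section{Metrics, Diffeomorphisms and Hadamard Spaces}\label{sec:prelim}

\subsection{Sobolev Metrics on $\M$}

For an integer $s>n/2+1$, the set $\M^s$ is open in the Hilbert space of symmetric $(0,2)$-tensors of class $H^s$. For $g\in\M^s$, $k\le s$ and a tensor field $T$ of class $H^k$, put
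\begin{equation}\label{eq:sob}
\|T\|_{k,g}^2:=\sum_{j=0}^k\int_M|\nabla^jT|_g^2\,d\mu_g ,
\end{equation}
where $\nabla$ and $\mu_g$ are the connection and volume measure of $g$. These norms are $\D$-invariant, and the associated scalar products depend smoothly on $g$ (cf.\ \cite{Eb}). The case $k=0$ gives the $L^2$ metric. The case $k=s$ gives a Riemannian metric $G$ on $\M^s$ that is \emph{strong}, meaning that it induces the Hilbert space topology on each tangent space.

\subsection{The Diffeomorphism Group}

For open $V\subseteq M$, let $\D(V)$ be the group of diffeomorphisms joined to the identity by an isotopy supported in a compact subset of $V$. Thus $\D(M)=\DO$. We use two classical facts \cite[Ch.~2]{Ba}. The first is \emph{fragmentation}: if $V$ is the union of open sets $V_i$, then the groups $\D(V_i)$ generate $\D(V)$. The second is Thurston's theorem that $\D(V)$ is simple for connected $V$. It implies that $\D(V)$ is generated by flows of vector fields with compact support in $V$.

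We also need the following result of Militon.

\begin{prop}[{\cite[Lemme 1 of the arXiv version]{Mil}}]\label{prop:militon}
There are neighborhoods $U_j$ of the identity in $\DO$ and numbers $k_j>0$ with the following property. For any sequence $\varphi_j\in U_j$ there is a finite set $T\subset\DO$ such that, for every $j$, $\varphi_j$ is a product of at most $k_j$ elements of $T\cup T^{-1}$.
\end{prop}

\subsection{Hadamard Spaces}

Our reference is \cite[Ch.~II.1--II.3]{BH}. Let $(X,d)$ be a Hadamard space and $O\subset X$ a nonempty bounded set. The function $p\mapsto\sup_{q\in O}d(p,q)$ has a unique minimum point $c(O)$, the \emph{circumcenter}, and we denote its minimum by $\rad O$. Strong convexity of the squared distance gives
\begin{equation}\label{eq:center}
d(p,c(O))^2\le\sup_{q\in O}d(p,q)^2-(\rad O)^2\qquad(p\in X).
\end{equation}
A group $H$ of isometries with a bounded orbit fixes the circumcenter of that orbit. In this case we call $H$ \emph{elliptic}. Its fixed point set $\Fix H$ is closed and convex.

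The nearest point projection $\pi_C$ onto a nonempty closed convex set $C$ is $1$-Lipschitz. If $C'\subseteq C$ is another such set, then
\begin{equation}\label{eq:proj}
d(\pi_Cp,\pi_{C'}p)^2\le d(p,C')^2-d(p,C)^2 .
\end{equation}

For a set $S$ of isometries we write
\[
|S|_p:=\sup_{\varphi\in S}d(\varphi p,p).
\]
Then $|ST|_p\le|S|_p+|T|_p$, $|S^{-1}|_p=|S|_p$, $|hSh^{-1}|_{hp}=|S|_p$ and $|S|_q\le|S|_p+2d(p,q)$.

\section{Actions on Hadamard spaces}\label{sec:actions}

In this section and the next, we fix an isometric action of $\DO$ on a Hadamard space $X$.

\subsection{Bounded sets and almost fixed points}

Our first lemma is the substitute for continuity of the action. Hurtado \cite{Hu} uses Militon's result in a similar way.

\begin{lem}\label{lem:U}
There is a symmetric neighborhood $U$ of the identity in $\DO$ such that $|U|_p<\infty$ for all $p\in X$.
\end{lem}

\begin{proof}
It suffices to consider one point $p$. If $|U_j|_p=\infty$ for all $j$ in Proposition \ref{prop:militon}, choose $\varphi_j\in U_j$ with $|\varphi_j|_p>jk_j$. The proposition gives a finite $T$ with $|\varphi_j|_p\le k_j|T|_p$ for all $j$, a contradiction. So we may take $U=U_j\cap U_j^{-1}$ for some $j$.
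\end{proof}

The next argument is used in \cite{BF} for the powers of a single set.

\begin{lem}\label{lem:center}
Let $T_1,\dots,T_N$ be sets of isometries of $X$, each containing the identity, and suppose $|T_N\cdots T_1|_p\le A<\infty$. Then there are an index $j$ and a point $q$ with
\[
d(p,q)\le A\qquad\text{and}\qquad|T_j|_q\le 2A/\sqrt N .
\]
\end{lem}

\begin{proof}
Let $O_0=\{p\}$ and $O_j=T_jO_{j-1}$. These sets increase, and $\rad O_N\le A$. Hence there is a $j$ with $(\rad O_j)^2-(\rad O_{j-1})^2\le A^2/N$. Put $q=c(O_{j-1})$. Since $p\in O_{j-1}$, we have $d(p,q)\le A$.

For $\varphi\in T_j$, the set $\varphi O_{j-1}$ lies in $O_j$ and has circumcenter $\varphi q$. Applying \eqref{eq:center} to this set and the point $c(O_j)$ gives $d(c(O_j),\varphi q)\le A/\sqrt N$. This holds in particular for the identity, so $d(q,\varphi q)\le2A/\sqrt N$.
\end{proof}

\subsection{From local to global fixed points}

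A group generated by elliptic subgroups need not be elliptic. For the groups $\D(V)$, however, we can glue fixed points along a generic hypersurface.

\begin{lem}\label{lem:glue}
Let $V,W\subseteq M$ be open sets such that $\D(V)$ and $\D(W)$ are elliptic, and let $K\subset W$ be compact. Then there is an open set $W'\supseteq K$ such that $\D(W'\cup V)$ is elliptic.
\end{lem}

\begin{proof}
Choose a smooth $u:M\to[0,1]$ equal to $0$ on $K$ and to $1$ outside $W$. For $0<t<1$ put
\[
W_t=\{u<t\}\subseteq W,\qquad V_t=V\cap\{u>t\}.
\]
Let $\pi_t$ and $\pi'_t$ be the projections onto $\Fix\D(W_t)$ and $\Fix\D(V_t)$. Both families of fixed point sets are monotone in $t$. By \eqref{eq:proj}, for each $p$ the curves $t\mapsto\pi_tp$ and $t\mapsto\pi'_tp$ have at most countably many discontinuities.

Fix $p\in X$. By Sard's theorem we can choose a regular value $t\in(0,1)$ of $u$ at which the curve $\tau\mapsto\pi'_\tau p$ is continuous, and at which the curves $\tau\mapsto\pi_\tau\pi'_ap$ are continuous for all rational $a\in(0,1)$. The point $q=\pi'_tp$ is then a limit of points $\pi'_ap$ with $a$ rational. As the projections are $1$-Lipschitz, $\tau\mapsto\pi_\tau q$ is also continuous at $t$.

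Let $z=\pi_tq$. This point is fixed by $\D(W_t)$. The group $\D(V_t)$ commutes with $\D(W_t)$, hence with $\pi_t$, and it fixes $q$. So it fixes $z$ as well. Moreover,
\begin{equation}\label{eq:almost}
|\D(W_\tau)|_z\le2\,d(\pi_\tau q,z)\longrightarrow0\qquad\text{as }\tau\downarrow t .
\end{equation}

Around any point of $V\cap\{u=t\}$, choose a coordinate cube $Q=(-e,e)^n\subset V$ whose last coordinate is $y=u-t$. We claim that $\D(Q)$ fixes $z$. Let $\varphi\in\D(Q)$, with an isotopy supported in $[-e',e']^n$, where $e'<e$. Given $\tau\in(t,1)$, choose $\chi\ge0$ with compact support in $Q\cap W_\tau$ and equal to $1$ on $[-e',e']^{n-1}\times[-e',0]$. The time-$e$ map $\psi$ of the vector field $\chi\,\partial_y$ belongs to $\D(W_\tau)$ and carries $[-e',e']^n$ into $Q\cap\{y>0\}$. Therefore $\psi\varphi\psi^{-1}$ belongs to $\D(V_t)$ and fixes $z$, so
\[
|\varphi|_z\le2|\psi|_z\le2|\D(W_\tau)|_z .
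\]
The claim now follows from \eqref{eq:almost}.

The sets $W_t$, $V_t$ and the cubes $Q$ cover $W_t\cup V$. By fragmentation, $\D(W_t\cup V)$ fixes $z$.
\end{proof}

\begin{prop}\label{prop:global}
If every point of $M$ has an open neighborhood $V$ with $\D(V)$ elliptic, then $\DO$ is elliptic.
\end{prop}

\begin{proof}
Cover $M$ by finitely many compact sets $K_i$, each contained in such a neighborhood. By Lemma \ref{lem:glue} and induction, each $K_1\cup\dots\cup K_i$ has an open neighborhood $W$ with $\D(W)$ elliptic. At the last step $W=M$.
\end{proof}

\section{$\DO$ has a fixed point}\label{sec:main}

By Proposition \ref{prop:global}, we may work in a chart, which we identify with $\R^n$. We write its points as $\zeta=(x,y)$ with $x\in\R^{n-1}$ and $y\in\R$, and we let $B_R$ be the open ball of radius $R$ about the origin. We will construct a set $S\subset\D(\R^n)$, show that a rescaled copy of it has a fixed point, and then show that this copy generates a sufficiently large group.

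\subsection{A set of generators}

For $f\in C_c^\infty(\R^{n-1})$ and $v\in\R^{n-1}$, define the shears
\[
\sigma_f(x,y)=(x,y+f(x)),\qquad\tau_v(x,y)=(x+yv,y).
\]
A compactly supported diffeomorphism $c$ of $\R$ acts on $\R^n$ by $(x,y)\mapsto(x,c(y))$. These maps do not have compact support in $\R^n$, so we localize them by a commutator, a familiar device in the study of distortion \cite{CF,Mil}:
\[
a(f,c):=c\,\sigma_f\,c^{-1}\sigma_f^{-1}.
\]
This map preserves each vertical line. Its restriction to the line over $x$ depends only on $c$ and the number $f(x)$, and is the identity if $f(x)=0$. If $\supp c\subseteq[-t,t]$, then
\begin{equation}\label{eq:supp}
\supp a(f,c)\subseteq\supp f\times[-t-\|f\|_\infty,\;t+\|f\|_\infty].
\end{equation}
Scaling $f$ to zero shows that $a(f,c)\in\D(\R^n)$.

Fix a diffeomorphism $c_0$ of $\R$ with $c_0(y)=2y$ for $|y|\le2$ and $c_0(y)=y$ for $|y|\ge5$. From $2\bigl((y-t)/2+t\bigr)=y+t$ we obtain
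\begin{equation}\label{eq:shear}
a(f,c_0)=\sigma_f\quad\text{on }\{|y|\le3\},\qquad\text{if }\|f\|_\infty\le1 .
\end{equation}
Fix also a smooth $f_*:\R^{n-1}\to[0,20]$ supported in $\{|x|\le2\}$ and equal to $20$ on $\{|x|\le1\}$. Put $Z=\{|x|\le1,\ |y|\le6\}$. If $\supp c\subseteq[-5,5]$, then $\sigma_{f_*}c^{-1}\sigma_{f_*}^{-1}$ is the identity on $Z$. Hence
\begin{equation}\label{eq:c}
a(f_*,c)=c\quad\text{on }Z,\qquad\text{and}\qquad c(Z)=Z .
\end{equation}

\begin{dfn}\label{dfn:S}
Let $l,r\ge1$ be integers and $0<\eta\le1$. Put $\epsilon=2^{-l}$, let $\lambda(\zeta)=\epsilon\zeta$, and let $c_i=\lambda^ic_0\lambda^{-i}$. Let $\mathcal F$ consist of $f_*$ and all smooth $f$ supported in $\{|x|\le2\}$ with $\|f\|_{C^r}\le\eta$. We define
\[
S=\bigl\{\tau_v\,a(f,c_i)\,\tau_v^{-1}\ \big|\ v\in\{0,e_1,\dots,e_{n-1}\},\ f\in\mathcal F,\ i\in\{0,1\}\bigr\}
\]
and $S_i=\lambda^iS\lambda^{-i}$ for $i\ge0$.
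\end{dfn}

The set $S$ contains the identity, and by \eqref{eq:supp} its elements are supported in $B_{40}$. The parameters $l,r,\eta$ will be chosen at the end of this subsection. In this section, $C$ denotes constants that may depend on them and on $n$.

\begin{dfn}
A \emph{word of length at most $k$} is a product of at most $k$ elements of $S\cup S^{-1}$. A diffeomorphism $\varphi$ of $\R^n$ has \emph{cost at most $k$ on} a set $E$ if it agrees on $E$ with such a word.
\end{dfn}

If $\varphi$ and $w$ agree on $\supp\psi$, then $\varphi\psi\varphi^{-1}=w\psi w^{-1}$. So conjugating a word supported in $E$ by a map of cost at most $k$ on $E$ gives another word, longer by at most $2k$.

\begin{lem}\label{lem:shear}
Let $F$ be smooth and supported in $\{|x|\le1\}$, with $\|F\|_\infty\le1$. There is a word $w_F$ of length at most $C\log(2+\|F\|_{C^r})$ that is supported in $Z$ and agrees with $\sigma_F$ on $\{|y|\le1\}$. It involves only generators with $v=0$.
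\end{lem}

\begin{proof}
Let $k\ge0$ be the least integer with $2^{-k}\|F\|_{C^r}\le\eta$, and put
\[
w_F=c_0^k\,a(2^{-k}F,c_0)\,c_0^{-k}.
\]
The middle factor belongs to $S$ and is supported in $Z$. By \eqref{eq:c} we may replace the conjugating map $c_0$ by $a(f_*,c_0)$, so $w_F$ is a word of length at most $2k+1$, supported in $Z$. For $|y|\le1$, equation \eqref{eq:shear} shows that the three factors act by
\[
y\longmapsto2^{-k}y\longmapsto2^{-k}(y+F(x))\longmapsto y+F(x).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:affine}
There is $\rho\in(0,1/4)$, depending only on $n$, such that each of the following maps has cost at most $C$ on $B_\rho$:
\begin{enumerate}
\item translations by vectors of norm at most $\rho$;
\item elements of $\mathrm{SO}(n)$, and the maps $\tau_v$ with $|v|\le1$;
\item the maps $(x,y)\mapsto(x/2,y)$ and $(x,y)\mapsto(x/2,y/2)$.
\end{enumerate}
\end{lem}

\begin{proof}
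The vectors $u_v=(v,1)$, $v\in\{0,e_1,\dots,e_{n-1}\}$, form a basis of $\R^n$. Let $(\xi_v)$ be the dual basis. Call a map \emph{elementary} if it has the form $\zeta\mapsto\zeta+\ell(\zeta)u_v$, where $\ell$ is either a constant $t$ or $t\xi_{v'}$ with $v'\ne v$, and $|t|\le t_0$. Since $\ell$ is constant along $u_v$, we have $\ell(x,y)=\ell(x-yv,0)$.

Let $F(x)=\chi(x)\ell(x,0)$, where $\chi$ is a fixed cutoff function supported in $\{|x|\le1\}$ and equal to $1$ on $\{|x|\le1/2\}$. Choose $t_0=t_0(n)>0$ so that always $\|F\|_\infty\le1$. On $B_{1/4}$, the elementary map agrees with $\tau_vw_F\tau_v^{-1}$. By the last assertion of Lemma \ref{lem:shear}, this is a word of length at most $C$. By \eqref{eq:c}, the map $\delta(x,y)=(x,y/2)$ has cost at most $1$ on $B_{1/4}$.

The linear elementary maps form a compact symmetric set that contains the identity and generates $\mathrm{SL}_n(\R)$. By Baire's theorem, every compact subset of $\mathrm{SL}_n(\R)$ lies in some power of this set. A small translation is a product of $n$ elementary maps. The maps in (3) are $A\delta^{n-1}$ and $A\delta^n$, where $A(x,y)=(x/2,2^{n-1}y)$ has determinant one. Thus each listed map is a product of boundedly many elementary maps and copies of $\delta$, with a bound depending only on $n$. If $\rho=\rho(n)$ is small enough, all partial products carry $B_\rho$ into $B_{1/4}$, and we may add up the costs.
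\end{proof}

We now fix the parameters. First choose $l$ with $40\epsilon\le\rho/10$, so that the elements of $S_1$ are supported in $B_{\rho/10}$. This is possible because $\rho$ does not depend on $l,r,\eta$. Then choose $r$ and $\eta$ so that all generators with $f\ne f_*$ lie in the neighborhood $U$ of Lemma \ref{lem:U}. This is possible because the $2n$ maps $f\mapsto\tau_va(f,c_i)\tau_v^{-1}$ are continuous in the $C^\infty$ topology. Only finitely many generators remain, so
\begin{equation}\label{eq:finite}
|S|_p<\infty\qquad\text{for all }p\in X .
\end{equation}

\subsection{Many copies at logarithmic cost}

The next proposition is the heart of the proof.

\begin{prop}\label{prop:copies}
Let $k\ge1$ and $N=2^k$. There are words $h_1,\dots,h_N$ of length at most $Ck$ such that, for every choice of $s_1,\dots,s_N\in S_1$, the maps $h_js_jh_j^{-1}$ commute with one another and their product is a word of length at most $Ck$. The constant $C$ is independent of $k$ and of the $s_j$.
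\end{prop}

\begin{proof}
Put $x_j=\frac{j\rho}{4N}e_1$ and $\alpha_j(x,y)=(x_j+x/N,\,y)$. The map $(x,y)\mapsto(x/2,y)$ sends $B_\rho$ into itself, so by Lemma \ref{lem:affine}, $\alpha_j$ agrees on $B_\rho$ with a word $h_j$ of length at most $Ck$. The maps $h_js_jh_j^{-1}=\alpha_js_j\alpha_j^{-1}$ are supported in the disjoint cylinders $\{|x-x_j|<\rho/(10N)\}$, so they commute.

Each $s_j$ has the form $\tau_va(f_j,c_i)\tau_v^{-1}$, where now $i\in\{1,2\}$ and
\[
\supp f_j\subseteq\{|x|\le2\epsilon\},\qquad\|f_j\|_\infty\le20\epsilon,\qquad\|f_j\|_{C^r}\le C .
\]
There are only $2n$ possibilities for $(v,i)$. It therefore suffices to treat the product over a set $J$ of indices that share the same $(v,i)$. The map $\alpha_j$ commutes with $c_i$, and $\alpha_j\tau_v\alpha_j^{-1}=\tau_{v/N}$ does not depend on $j$. Consequently
\begin{equation}\label{eq:product}
\prod_{j\in J}\alpha_js_j\alpha_j^{-1}=\tau_{v/N}\,a(F,c_i)\,\tau_{v/N}^{-1},\qquad F(x)=\sum_{j\in J}f_j\bigl(N(x-x_j)\bigr).
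\end{equation}
Here we have used that the summands of $F$ have disjoint supports. For the same reason, $\|F\|_\infty\le20\epsilon$ and $\|F\|_{C^r}\le CN^r$. Also, $F$ is supported in $\{|x|\le\rho/2\}$.

Lemma \ref{lem:shear} provides a word $w_F$ of length at most $Ck$, supported in $Z$. It agrees with $\sigma_F$ on the slab $\{|y|\le1\}$, which contains the support of $c_i$. Hence $\sigma_Fc_i^{-1}\sigma_F^{-1}=w_Fc_i^{-1}w_F^{-1}$, and
\[
a(F,c_i)=(c_i\,w_F\,c_i^{-1})\,w_F^{-1}.
\]
By \eqref{eq:c}, $c_0$ and $c_1$ preserve $Z$ and have cost at most $1$ there. Since $c_0^{-l}(y)=\epsilon y$ on $\supp c_1$, we have $c_2=c_0^{-l}c_1c_0^l$, so $c_2$ has cost at most $2l+1$ on $Z$. It follows that $a(F,c_i)$ is a word of length at most $Ck$.

By \eqref{eq:supp}, this word is supported in $\{|x|\le\rho/2,\ |y|\le25\epsilon\}\subset B_\rho$. On $B_\rho$ the map $\tau_{v/N}$ has cost at most $C$. So \eqref{eq:product} is a word of length at most $Ck$.
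\end{proof}

Combined with Lemma \ref{lem:center}, this lets us halve displacements, at the price of passing from $S_i$ to the smaller copy $S_{i+1}$. The loss of scale can be undone in the limit.

\begin{prop}\label{prop:S1}
There is a point of $X$ fixed by every element of $S_1$.
\end{prop}

\begin{proof}
Proposition \ref{prop:copies} is a statement about the group $\D(\R^n)$ alone. After conjugation by $\lambda^i$, it holds with the same constant for $S_i$ and $S_{i+1}$ in place of $S$ and $S_1$.

Suppose $|S_i|_p<\infty$, and let $h_j$ be the resulting words in $S_i$. Apply Lemma \ref{lem:center} with $T_j=h_jS_{i+1}h_j^{-1}$ and $A=Ck|S_i|_p$. With $j$ and $q$ as in that lemma, the point $p'=h_j^{-1}q$ satisfies
\[
|S_{i+1}|_{p'}\le2Ck\,2^{-k/2}\,|S_i|_p,\qquad d(p,p')\le|h_j|_p+d(p,q)\le2Ck\,|S_i|_p .
\]
Fix $k$ so large that $2Ck2^{-k/2}\le1/2$. Starting from any $p_0$ and using \eqref{eq:finite}, we obtain points $p_i$ with $|S_i|_{p_i}=O(2^{-i})$ and $d(p_i,p_{i+1})=O(2^{-i})$. They converge to a point $p_\infty$, and
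\begin{equation}\label{eq:decay}
|S_i|_{p_\infty}=O(2^{-i}).
\end{equation}

By Lemma \ref{lem:affine}, $\lambda$ agrees on $B_\rho$ with a word $w$, say of length $L$. Then $w_i=\lambda^iw\lambda^{-i}$ is a product of $L$ elements of $S_i\cup S_i^{-1}$, and $w_iS_{i+1}w_i^{-1}=S_{i+2}$. Set
\[
z_i=(w_{i-1}\cdots w_1w_0)^{-1}p_\infty .
\]
Then
\[
|S_1|_{z_i}=|S_{i+1}|_{p_\infty},\qquad d(z_i,z_{i+1})=|w_i|_{p_\infty}\le L\,|S_i|_{p_\infty}.
\]
By \eqref{eq:decay}, the $z_i$ converge to a point $z$ with $|S_1|_z=0$.
\end{proof}

\subsection{Proof of the main result}

It remains to see that $S$ generates enough diffeomorphisms.

\begin{lem}\label{lem:dense}
The $C^\infty$ closure $\Gamma$ of the group generated by $S$ contains $\D(B_\rho)$.
\end{lem}

\begin{proof}
Let $\mathfrak g$ be the set of vector fields supported in $\overline{B}_{40}$ whose flows lie in $\Gamma$. It is closed in the $C^\infty$ topology. If $\gamma_t$ is a smooth curve in $\Gamma$ with $\gamma_0=\mathrm{id}$ and initial velocity $Y$, then $(\gamma_{t/k})^k$ converges in $C^\infty$ to the time-$t$ map of $Y$. (This is the convergence of Euler's method, applied to the induced maps on jets of each order.) Hence $Y\in\mathfrak g$. Applying this to the product of two flows shows that $\mathfrak g$ is a vector space.

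Choose a nonzero $f\ge0$ supported in $\{|x|\le\rho/2\}$. For small $t$ we have $a(tf,c_1)\in S$, and differentiating at $t=0$ gives $\psi\,e_n\in\mathfrak g$, where
\[
\psi(x,y)=f(x)\bigl(c_1'(c_1^{-1}(y))-1\bigr).
\]
The function $\psi$ is supported in $B_\rho$. Its integral is positive, because $\int(c_1'-1)=0$ and therefore
\[
\int_\R\bigl(c_1'(c_1^{-1}(y))-1\bigr)\,dy=\int_\R(c_1'-1)c_1'=\int_\R(c_1'-1)^2>0 .
\]

Let $R\in\mathrm{SO}(n)$, $|\omega|\le\rho$ and $k\ge0$. By Lemma \ref{lem:affine}, the map $\zeta\mapsto\omega+2^{-k}R\zeta$ agrees on $B_\rho$ with a word. Conjugating by this word, we find that $\mathfrak g$ contains the vector field
\[
\zeta\longmapsto2^{kn}\psi\bigl(2^kR^{-1}(\zeta-\omega)\bigr)\,Re_n .
\]
Integrate this against $u(\omega)\,d\omega$, where $u\in C_c^\infty(B_\rho)$, and let $k\to\infty$. Both the Riemann sums and the limit converge in $C^\infty$, so $u\,Re_n\in\mathfrak g$. Thus $\mathfrak g$ contains every vector field with compact support in $B_\rho$, and the flows of these fields generate $\D(B_\rho)$.
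\end{proof}

\begin{proof}[Proof of Theorem A]
Let $z$ be fixed by $S_1$. Conjugating Lemma \ref{lem:dense} by $\lambda$, we see that $\D(B_{\epsilon\rho})$ lies in the closure of the group $\langle S_1\rangle$, and hence in $\langle S_1\rangle U$. So $|\D(B_{\epsilon\rho})|_z\le|U|_z<\infty$, and $\D(B_{\epsilon\rho})$ is elliptic. The chart could be centered at any point of $M$, so Proposition \ref{prop:global} shows that $\DO$ has a fixed point.

For the second assertion, apply this to the completion of $\M$. The existence of a fixed point implies that all orbits are bounded. The fixed point is not in $\M$, since a diffeomorphism with a linearly contracting fixed point preserves no Riemannian metric.
\end{proof}

The last paragraph applies equally to Sobolev metrics, continuous metrics, or metrics of unit volume. In the Riemannian setting it gives the following.

\begin{cor}
Every complete $\DO$-invariant strong Riemannian metric on $\M^s$ has a tangent plane of positive sectional curvature.
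\end{cor}

\begin{proof}
The manifold $\M^s$ is convex, hence simply connected. If the curvature were nonpositive, the Cartan--Hadamard theorem for Hilbert manifolds \cite[Chs.~IX, XI]{La} would make $\M^s$ a Hadamard space. But $\DO$ has no fixed point in $\M^s$.
\end{proof}

For the full group $\D$, Theorem A says that unbounded actions come only from the mapping class group, as in Teichm\"uller theory.

\begin{cor}
Let $\D$ act isometrically on a Hadamard space $X$. There is an equivariant $1$-Lipschitz retraction of $X$ onto a closed convex subset on which the action factors through $\D/\DO$. In particular, $\inf_pd(\varphi p,p)$ depends only on the isotopy class of $\varphi$.
\end{cor}

\begin{proof}
Project onto $\Fix\DO$, which is $\D$-invariant because $\DO$ is normal.
\end{proof}

\begin{rmk}\label{rmk:sharp}
For $M=S^1$, the group $\DO$ acts on $L^2(S^1\times S^1)$ by affine isometries with unbounded orbits, through the Liouville cocycle (see \cite{Na}). Our proof used $n\ge2$ in order to have the variable $x$.

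The analogous statement for volume-preserving diffeomorphisms fails in every dimension $n\ge2$. Indeed, the derivatives of the powers of a twist map grow linearly on a set of positive measure. These powers therefore have unbounded orbits in the space of metrics with a fixed volume form, whose $L^2$ completion is a Hadamard space.
\end{rmk}

\section{One additional point suffices}\label{sec:cone}

We prove Theorem B by writing $\M^s$ as a cone over the hypersurface
\[
\N=\{g\in\M^s\mid\Vol(M,g)=1\}.
\]
By Berestovskii's theorem \cite[II.3.14]{BH}, the Euclidean cone over a metric space is CAT(0) exactly when the space is CAT(1). We will obtain a complete invariant CAT(1) metric on $\N$ from $G$ by a conformal change, in the spirit of Greene's construction of metrics of bounded curvature \cite{Gr}.

Fix $s\ge n+4$ and put $m=\lfloor n/2\rfloor+2$, so that $H^m\subset C^1$ and $2m\le s$. In this section, $C$ and $c$ denote positive constants depending only on $n$ and $s$.

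\subsection{A criterion for the CAT(1) property}

The following is the usual comparison argument, arranged so as to avoid local compactness.

\begin{lem}\label{lem:cat1}
Let $(N,\gamma)$ be a connected, complete, strong Riemannian Hilbert manifold with sectional curvature bounded above. Suppose there are $r_0>0$ and $L\ge1$ such that each $p\in N$ is joined to each $q\in B(p,r_0)$ by a $C^1$ path of length at most $L\,d_\gamma(p,q)$, depending continuously on $q$. Then a sufficiently large constant multiple of $\gamma$ is CAT(1).
\end{lem}

\begin{proof}
Put $R=10L$, and rescale so that $r_0\ge4$ and the curvature is at most $R^{-2}$. A normal Jacobi field along a unit speed geodesic satisfies $|J|''\ge-R^{-2}|J|$ where $J\ne0$. By Sturm comparison, $|d(\exp_p)_vw|\ge|w|/2$ for $|v|<R$. These differentials depend continuously on $v$ and equal the identity at $v=0$, so they are invertible. Thus $\exp_p$ is a local diffeomorphism on $\{|v|<R\}$, and every path from $p$ of length less than $R/2$ lifts to this ball, starting at $0$.

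Lifting the given paths yields a continuous right inverse $\sigma$ of $\exp_p$ on $B(p,4)$ with $\sigma(p)=0$. By uniqueness of lifts, $\sigma(\exp_ptv)=tv$ for $|v|<4$ and $0\le t\le1$. So $\exp_p$ is injective on $\{|v|<4\}$. By the Gauss lemma, it maps this ball onto $B(p,4)$, and the radial geodesics are the unique shortest paths.

Now take a geodesic triangle of perimeter less than $2\pi$ with a vertex $p$. The opposite side lies in $B(p,\pi)$. Lift it to $T_pN$, and map it to the unit sphere of $T_pN\oplus\R$ by the exponential mapping of that sphere at a pole. The Jacobi field comparison shows that its length does not increase. Hence the angle at $p$ is at most the spherical comparison angle. This is the CAT(1) condition \cite[II.1.7]{BH}.
\end{proof}

\subsection{A smooth Sobolev constant}

Let $E=\bigoplus_{j=0}^{s+2}(T^*M)^{\otimes j}$. For $g\in\M^s$ and $x\in M$, let $\beta_g(x)$ be the squared Hilbert--Schmidt norm of the evaluation map
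\[
\mathrm{ev}_x:\bigl(H^m(E),\|\cdot\|_{m,g}\bigr)\longrightarrow(E_x,|\cdot|_g),
\]
and put $b(g)=\max_M\beta_g$. Since $H^m\subset C^1$, the operator $\mathrm{ev}_x$ is Lipschitz in $x$ in local trivializations, so $\beta_g$ is a Lipschitz function. The map $g\mapsto\beta_g\in C^0(M)$ is smooth and $\D$-equivariant, because the scalar products involved are. By definition,
\begin{equation}\label{eq:sup}
\sup_M|T|_g\le\sqrt{b(g)}\,\|T\|_{m,g}.
\end{equation}
Taking $T=1$ shows that $b\ge1$ on $\N$. For a tangent vector $h$ at $g$ we abbreviate
\[
[h]_g:=\sqrt{b(g)}\,\|h\|_{s,g}.
\]

\begin{lem}\label{lem:tame}
Let $\Phi(g)$ be either $\beta_g(x)$ for a fixed $x$, or $\|T\|_{s,g}^2$ for a fixed $(0,2)$-tensor $T$ of class $H^s$. Then
\begin{equation}\label{eq:tame}
\Bigl|\tfrac{d^j}{dt^j}\big|_{t=0}\Phi(g+th)\Bigr|\le C\,[h]_g^j\,\Phi(g),\qquad j=1,2 .
\end{equation}
Moreover, there is $c>0$ such that $\mathcal W_g=\{g+h\mid[h]_g\le c\}$ lies in $\M^s$, and $\frac12\Phi(g)\le\Phi\le2\Phi(g)$ on $\mathcal W_g$.
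\end{lem}

\begin{proof}
We first prove \eqref{eq:tame} for $\|T\|_{k,g}^2$, both when $k=s$ with $T$ as stated and when $k=m$ with $T\in H^m(E)$. The connection $\nabla_t$ of $g+th$ differs from $\nabla$ by contractions of $t(g+th)^{-1}\otimes\nabla h$. For $e\le k$, the $j$-th derivative of $\nabla_t^eT$ at $t=0$ is therefore a universal linear combination of contractions of
\[
\nabla^{a_0}T\otimes\nabla^{a_1}h\otimes\dots\otimes\nabla^{a_j}h,\qquad a_0+\dots+a_j=e .
\]
If $k=s$, we estimate a factor of highest order in $L^2$. The other $j$ factors have order at most $s/2\le s-m$, and we estimate them by \eqref{eq:sup}. If $k=m$, we estimate $\nabla^{a_0}T$ in $L^2$ and the other factors, of order at most $m\le s-m$, by \eqref{eq:sup}. In both cases the $L^2$ norm of the product is at most $[h]_g^j\|T\|_{k,g}$. Each derivative falling on the fiber metric or the measure in \eqref{eq:sob} contributes a factor of at most $C\sup|h|_g\le C[h]_g$. This proves the estimate for the norms.

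Next, represent the scalar products of $g+th$ on $H^m(E)$ and on $E_x$ by self-adjoint operators $A_t$ and $P_t$ relative to those of $g$. These operators equal the identity at $t=0$, and by the above their $j$-th derivatives there have norm at most $C[h]_g^j$. Since
\[
\beta_{g+th}(x)=\tr\bigl(P_t\,\mathrm{ev}_x\,A_t^{-1}\,\mathrm{ev}_x^*\bigr),
\]
we obtain \eqref{eq:tame} for $\beta_g(x)$.

Finally, $g+th$ is positive definite for $0\le t\le1$ if $[h]_g<1$. By \eqref{eq:tame}, the locally Lipschitz function $\nu(t)=[h]_{g+th}$ satisfies $\nu'\le C\nu^2$ almost everywhere. For small $c$, $\nu(0)\le c$ implies $\nu\le2c$ on $[0,1]$. Integrating \eqref{eq:tame} then gives the last assertion.
\end{proof}

The function $b$ is a maximum and need not be smooth. We replace it with a smooth function that keeps the one-sided Hessian bound a maximum would have.

\begin{lem}\label{lem:weight}
The sectional curvature of $(\N,G)$ at $g$ is at most $Cb(g)$. Furthermore, there is a smooth $\D$-invariant function $\Lambda$ on $\N$ such that, with respect to $G$,
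\[
b\le\Lambda\le2b,\qquad\operatorname{Hess}\log\Lambda\ge-Cb\,G .
\]
\end{lem}

\begin{proof}
In the linear chart of $\M^s$, Lemma \ref{lem:tame} bounds the first and second derivatives of $G$ by $C\sqrt b$ and $Cb$, measured with $G$. So the Christoffel form is bounded by $C\sqrt b$ and the curvature by $Cb$. Since $\nabla g=0$, the $G$-gradient of the volume is $g/2$, which has norm $\sqrt n/2$ on $\N$. The second derivative of the volume in the linear chart is bounded by $C\|h\|_{0,g}^2$. It follows that the second fundamental form of $\N$ is bounded by $C\sqrt b$. The Gauss equation gives the curvature bound. We also see that a unit speed geodesic $g_t$ of $\N$ satisfies $\|g_t''\|_{s,g_t}\le C\sqrt{b(g_t)}$.

For $g\in\N$, define $\Lambda(g)>b(g)$ by
\begin{equation}\label{eq:Lambda}
\int_M\bigl(\Lambda(g)-\beta_g\bigr)^{-n}\,d\mu_g=1 .
\end{equation}
The integral is strictly decreasing in $\Lambda$. It tends to infinity as $\Lambda\downarrow b(g)$, because $\beta_g$ is Lipschitz, and it is at most $1$ for $\Lambda=b(g)+1$. So $\Lambda$ is well defined and invariant, with $b<\Lambda\le b+1\le2b$. It is smooth by the implicit function theorem.

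Let $g_t$ be a unit speed geodesic of $\N$ with $g_0=g$. Write $\mu_{g_t}=e^{w}\mu_g$, $\beta=\beta_{g_t}$ and $\Lambda=\Lambda(g_t)$. At $t=0$, Lemma \ref{lem:tame}, \eqref{eq:sup} and the bound on $g''$ give
\[
\|\beta'\|_\infty\le Cb^{3/2},\quad\|\beta''\|_\infty\le Cb^2,\quad\|w'\|_\infty\le Cb^{1/2},\quad\|w''\|_\infty\le Cb .
\]
With $\ell=w-n\log(\Lambda-\beta)$, equation \eqref{eq:Lambda} reads $\int e^\ell\,d\mu_g=1$. Differentiating gives $\int\ell'e^\ell\,d\mu_g=0$ and $\int\ell''e^\ell\,d\mu_g\le0$, where
\[
\ell'=w'-n\frac{\Lambda'-\beta'}{\Lambda-\beta},\qquad\ell''\ge w''-n\frac{\Lambda''-\beta''}{\Lambda-\beta}.
\]
At $t=0$ we have $\int(\Lambda-\beta)^{-n-1}d\mu_g\ge1$ by Jensen's inequality. Solving for $\Lambda'$ and $\Lambda''$, we find
\[
|\Lambda'|\le\|\beta'\|_\infty+\|w'\|_\infty\le Cb^{3/2},\qquad\Lambda''\ge-\|\beta''\|_\infty-\|w''\|_\infty\ge-Cb^2 .
\]
Hence $(\log\Lambda)''\ge-Cb$.
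\end{proof}

\subsection{The cone metric}

\begin{prop}\label{prop:link}
A constant multiple of $\gamma=\Lambda G$ is a complete, $\D$-invariant, CAT(1) strong Riemannian metric on $\N$.
\end{prop}

\begin{proof}
Put $u=\frac12\log\Lambda$. For a plane with $G$-orthonormal basis $h_1,h_2$, the formula for a conformal change and Lemma \ref{lem:weight} give
\[
K_\gamma\le\Lambda^{-1}\bigl(K_G-\operatorname{Hess}u(h_1,h_1)-\operatorname{Hess}u(h_2,h_2)\bigr)\le C .
\]

Fix $g\in\N$. By Lemma \ref{lem:tame}, on $\mathcal W_g\cap\N$ the $\gamma$-norm is comparable, up to a factor $C$, with the constant Hilbert norm $[\,\cdot\,]_g$. So there is $r_0>0$, independent of $g$, such that paths from $g$ of $\gamma$-length less than $r_0$ stay in $\mathcal W_g$. Each point $g+h\in B(g,r_0)$ then satisfies $[h]_g\le C\,d_\gamma(g,g+h)$.

Join $g$ to such a point by the path
\[
t\longmapsto v(t)\,(g+th),\qquad v(t)=\Vol(M,g+th)^{-2/n},
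\]
which lies in $\N$ and depends continuously on $h$. We have $|v'|\le C\|h\|_{0,g}$ and $\|g\|_{s,g}=\sqrt n$. So the velocity of the path has $[\,\cdot\,]_g$-norm at most $C[h]_g$. After decreasing $r_0$, the path stays in $\mathcal W_g$, and its $\gamma$-length is at most $C[h]_g\le C\,d_\gamma(g,g+h)$.

These comparisons also show that a $d_\gamma$-Cauchy sequence eventually lies in a single set $\mathcal W_g\cap\N$ and is Cauchy in $H^s$. That set is closed in $H^s$, so $\gamma$ is complete. Since $\N$ is connected, Lemma \ref{lem:cat1} applies.
\end{proof}

\begin{proof}[Proof of Theorem B]
Rescale $\gamma$ as in Proposition \ref{prop:link}. Identify $\M^s$ equivariantly with $(0,\infty)\times\N$ by
\[
g\longmapsto\Bigl(\sqrt{\Vol(M,g)},\ \Vol(M,g)^{-2/n}g\Bigr),
\]
and give it the invariant strong Riemannian metric $dr^2+r^2\gamma$. Its distance function $d_*$ is that of the Euclidean cone over $(\N,d_\gamma)$ with the apex $0$ removed. The cone is complete because $\N$ is \cite[I.5.9]{BH}, and it is CAT(0) by Berestovskii's theorem.

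Restrict this Riemannian metric to $\M$. A $C^1$ path in $\M^s$ with endpoints in $\M$ can be approximated, together with its length, by polygonal paths with vertices in $\M$. So the induced distance on $\M$ is the restriction of $d_*$. Since $\M$ is dense in $\M^s$, its completion is $\M^s\cup\{0\}$.

Finally, suppose that $g_0,g_1\in\M$ and $d_*(\varphi_i^*g_1,g_0)\to0$ for some $\varphi_i\in\D$. A strong metric induces the manifold topology, so $\varphi_i^*g_1\to g_0$ in $H^s$, and hence uniformly. The maps $\varphi_i:(M,g_0)\to(M,g_1)$ thus have bi-Lipschitz constants tending to $1$. A subsequence converges to a distance-preserving bijection, which is smooth by the Myers--Steenrod theorem. So $g_0$ and $g_1$ lie in the same $\D$-orbit, and the quotient distance on $\M/\D$ is positive definite.
\end{proof}

\begin{rmk}
The $L^2$ metric is also a cone, with radial coordinate $\frac4{\sqrt n}\sqrt{\Vol(M,g)}$. The Lipschitz continuity of this function is the first step in Clarke's proof that $\M$ is a metric space \cite{C1}. For both the $L^2$ metric and the metric of Theorem B, the apex is a fixed point of $\DO$. Theorem A shows that such a point is forced by invariance and nonpositive curvature alone.
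\end{rmk}

Our results leave open the corresponding classification for a fixed volume form, where unbounded actions do exist. It would be interesting to know whether the $L^2$ metric is essentially their only source. For example, suppose that $M$ is simply connected with $n\ge3$, and that the identity component of the volume-preserving group acts continuously on a Hadamard space. We do not know whether its translation lengths must be proportional to those given by the $L^2$ metric.

\end{document}
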